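\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\e{\varepsilon}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\Large #1}\par\bigskip}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} : {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\it Proof} : }
\newcommand{\fin}{\hfill$\square$\par\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large PERIODIC ORBITS AND THE H\"OLDER INTEGRABILITY}
\centerline{\Large OF SYMPLECTIC TWIST MAPS}

\bigskip\bigskip

Let $F$ be a twist map of $T^*\T^d$ whose generating function $S$ is of class $C^2$ (the definitions are in section 1). M.~Arcostanzo proved in [Arc] that $F$ is without conjugate points if and only if $T^*\T^d$ is continuously foliated by invariant Lipschitz Lagrangian graphs. Keeping his assumptions on $S$, we replace the absence of conjugate points by a local condition on periodic orbits alone, and we show that the foliation is H\"older. On the annulus we find the critical exponent. We also show that the foliation need not come from continuous action-angle coordinates.

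\medskip
We identify $H^1(\T^d,\R)$ with $\R^d$. An open set $O\subset\R^d$ is called {\it integrable} if for each $c\in O$ there is a closed Lipschitz 1-form $P_c$ of class $c$ with invariant graph, such that $(x,c)\mapsto(x,P_c(x))$ is a homeomorphism from $\T^d\times O$ onto an open subset of $T^*\T^d$. These graphs are the {\it leaves}.

Two non-negative numbers are attached to a periodic orbit. Its {\it mean index} is the growth rate of the Morse index of its segments. Its {\it mean $c$-cost} is the amount by which its mean action, corrected by the class $c$, exceeds the least possible value.

\stat{Theorem 1}{For every twist map $F$ and every class $c$, the following are equivalent.

(a) The class $c$ has an integrable neighbourhood.

(b) For some $\e>0$, every periodic orbit of mean $c$-cost less than $\e$ has mean index $0$.

(c) For some $\e>0$, no periodic orbit of mean $c$-cost less than $\e$ has its mean index in $(0,\e)$.

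\noindent In particular, if all but finitely many periodic orbits have mean index $0$, then the whole of $T^*\T^d$ is foliated by invariant Lipschitz Lagrangian graphs.}

When $F$ is without conjugate points, every orbit has index $0$, so this contains the theorem of [Arc]. No non-degeneracy is assumed. For $d=1$, the theorem of [Arc] is due to Cheng and Sun [Ch-Su]. Florio and Le Calvez [Fl-LC] gave a version of it on bounded invariant essential annuli, under a hypothesis on almost every orbit. Tonelli flows without conjugate points are treated in [AABZ]. Combined with the theorem of Burago and Ivanov [Bu-Iv], our proof gives the following.

\stat{Corollary}{A non-flat smooth Riemannian metric on $\T^d$ has infinitely many geometrically distinct non-contractible closed geodesics with conjugate points.}

Here a closed geodesic is regarded as defined on the whole real line.

We turn to the regularity of the foliation. Arnaud and Zavidovique [Ar-Za] proved that it is $1/2$-H\"older when $d=1$. Let $\|\cdot\|$ be the uniform norm, and set
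$$\gamma_d=\frac{d+2}{2d+2}.$$

\stat{Theorem 2}{Let $O$ be integrable.

(i) The map $c\mapsto P_c$ is locally H\"older on $O$ with exponent $1/(d+2)$.

(ii) Lebesgue almost every point of the foliated set lies on a leaf $c$ such that $\|P_{c'}-P_c\|=O(|c'-c|^\gamma)$ as $c'\to c$, for every $\gamma<\gamma_d$.

(iii) If $d=1$, then $c\mapsto P_c$ is locally H\"older on $O$ with every exponent less than $\gamma_1=3/4$. The rotation number of the leaf $c$ is locally H\"older with every exponent less than $1$.}

The next result shows that $3/4$ is the critical exponent on the annulus, and that the dynamics on a leaf can be far from a rotation.

\stat{Theorem 3}{Let $d\geq1$. For each of the following properties, there are twist maps without conjugate points which have it and are arbitrarily $C^1$-close to $(x,p)\mapsto(x+p,p)$.

(i) For a prescribed $\gamma>\gamma_d$, the map $c\mapsto P_c$ is not locally $\gamma$-H\"older.

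(ii) The restriction of $F$ to one of the leaves has a wandering open set.}

For $d=1$, the leaf in (ii) carries a Denjoy counterexample. Whether this can happen for a $C^0$-integrable twist map of class $C^1$ is stated as an open question in [Ar-Za]. By the results of that paper, our map is not Lipschitz integrable. This answers, for $C^1$ twist maps, the analogue of Question 1 of [AABZ]. In any dimension, a map as in (ii) is not topologically conjugate to a map $(\theta,I)\mapsto(\theta+\rho(I),I)$, since all points of the latter are recurrent.

For $d\geq2$ we do not determine the best exponent valid on all leaves. It lies between $1/(d+2)$ and $\gamma_d$. Our examples are only $C^1$, and we do not discuss smoother maps.

\medskip
Sections 1 and 2 contain preliminaries. Theorem 1 and its corollary are proved in section 3, theorem 2 in sections 4 and 5, and theorem 3 in section 6.

\sect{1. Indices, loops and weak KAM solutions}

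As in [Arc], a generating function is a $C^2$ function $S$ on $\R^d\times\R^d$ such that $S(x+r,y+r)=S(x,y)$ for $r\in\Z^d$, and such that for some $A>0$
$$\sum_{i,j}\frac{\partial^2S}{\partial x_i\partial y_j}(x,y)\,\xi_i\xi_j\leq-A|\xi|^2 \quad\hbox{for all } x,y,\xi.$$
Then $S$ grows at least quadratically in $|y-x|$, and $y\mapsto\partial_1S(x,y)$ and $x\mapsto\partial_2S(x,y)$ are diffeomorphisms ([Go], [McK-Me-St]). The twist map is the $C^1$ symplectic diffeomorphism given by
$$F(x,-\partial_1S(x,y))=(y,\partial_2S(x,y)).$$
We use the same letters on the torus and on its universal cover. Orbits correspond to extremal sequences $(x_n)$ of the action $\sum S(x_n,x_{n+1})$. An extremal sequence is determined by two consecutive terms.

\medskip
An orbit is {\it disconjugate} if the Hessian of the action with fixed endpoints is positive definite on each of its segments. It is enough that all these Hessians be non-negative. Indeed, a null vector extended by zero is then a Jacobi field on a longer segment, and it vanishes at two consecutive times. In particular, orbits all of whose segments minimize the action are disconjugate. The map $F$ is without conjugate points exactly when all its orbits are disconjugate [Bi-McK].

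For an orbit of period $M$, let $i_n$ be the index of the Hessian on the segment $[0,n]$. Fixing the points $x_M,x_{2M},\dots$ shows that $ki_M\leq i_{kM}\leq k(i_M+d)$. The mean index is $\iota=\lim i_n/n$. It vanishes if and only if the orbit is disconjugate, and
$$i_M\geq M\iota-d.\eqno(1)$$

A {\it loop of type $(N,r)$ at $x$} is a sequence $x_0=x,\dots,x_N=x+r$, with $N\geq1$ and $r\in\Z^d$. We extend it by $x_{n+N}=x_n+r$. Its rotation vector is $r/N$, and its mean action is its action divided by $N$.

For $v\in\Q^d$, let $\beta(v)$ be the infimum of the mean actions of the loops with rotation vector $v$. Concatenating long repetitions of two loops shows that $\beta$ is convex. It extends to a convex superlinear function on $\R^d$, and we denote its Legendre transform by $\alpha$. These are Mather's functions. The {\it $c$-cost} of a loop of type $(N,r)$ is
$$\sum_{n=0}^{N-1}S(x_n,x_{n+1})-c\cdot r+N\alpha(c)\ \geq0,$$
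and its mean $c$-cost is this number divided by $N$.

\medskip
A {\it solution of class $c$} is a continuous function $W$ on $\R^d$ such that $W(0)=0$, $W(x)-c\cdot x$ is periodic, and
$$W(y)=\min_x\big(W(x)+S(x,y)\big)+\alpha(c).$$
Every class has a solution, and $\alpha(c)$ is the only constant for which this equation can be solved (see [Ga-Th]). We put
$$D_W(x,y)=S(x,y)+\alpha(c)+W(x)-W(y)\ \geq0.$$
We also regard $D_W$ as a function of the point $(x,-\partial_1S(x,y))$ of $T^*\T^d$. The $c$-cost of a loop is the sum of $D_W$ over its steps. We say that $W$ {\it calibrates} a point if $D_W$ vanishes along its whole orbit. Such an orbit is minimizing.

\stat{Lemma 1.1}{Let $Q$ be a compact set of classes. The solutions with class in $Q$ form a compact set for locally uniform convergence, and there is a constant $K$ such that each of them has the following properties.

(a) If $D_W(x,y)\leq1$, then $|y-x|\leq K$.

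(b) If $W$ calibrates $(x,p)$, then $|W(x+h)-W(x)-p\cdot h|\leq K|h|^2$ for $|h|\leq1$.

(c) If $W$ calibrates $(x,p)$ and $D_W(x,y)\leq1$, then $|\partial_1S(x,y)+p|^2\leq KD_W(x,y)$.

\noindent Moreover, the solutions which calibrate some point of a given compact set have bounded classes.}

\pf The inequality $D_W\geq0$ on $[0,1]^d\times[0,1]^d$ bounds $W(x)-c\cdot x$. With the growth of $S$, this gives (a). The equation then shows that the solutions are equi-Lipschitz, whence compactness.

Let $(x_n)$ be the orbit of $(x,p)$. We have
$$W(x_1)-S(x+h,x_1)-\alpha(c)\leq W(x+h)\leq W(x_{-1})+S(x_{-1},x+h)+\alpha(c),\eqno(2)$$
with equalities at $h=0$. This gives (b). By (b),
$$0\leq D_W(x+h,y)\leq D_W(x,y)+(\partial_1S(x,y)+p)\cdot h+C|h|^2.$$
Taking for $h$ a small negative multiple of $\partial_1S(x,y)+p$ gives (c).

Finally, as in [Arc, lemma 6.1], the inequality $D_W(x_0,x_1)+D_W(x_1,x_2)=0\leq D_W(x_0,x_2)$ bounds $\alpha(c)$ from above. \fin

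We call $x$ an {\it Aubry point} of $c$ if there is a sequence of loops at $x$ whose $c$-costs tend to $0$.

\stat{Lemma 1.2}{If $x$ is an Aubry point of $c$, there is a unique $p$ such that every solution of class $c$ calibrates $(x,p)$. For any sequence of loops as above, the initial momenta $-\partial_1S(x_0,x_1)$ tend to $p$.}

\pf By lemma 1.1(a), the extended loops have convergent subsequences. For each solution $W$ of class $c$, the function $D_W$ vanishes along any limit, which is therefore an orbit. By lemma 1.1(b), its momentum at $x$ is $dW(x)$. \fin

\sect{2. Integrable sets of cohomology classes}

The first proposition is a local form of the arguments of [Arc, section 7].

\stat{Proposition 2.1}{Let $O$ be open. If every point is an Aubry point of every $c\in O$, then $O$ is integrable. If moreover $O=\R^d$, the leaves fill $T^*\T^d$.}

\pf By lemmas 1.1(b) and 1.2, each $c\in O$ has a unique solution. It is of class $C^{1,1}$, and the graph of its differential $P_c$ is invariant. Compactness and uniqueness show that $P_c(x)$ is continuous in $(x,c)$.

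Suppose that $P_c(x)=P_{c'}(x)$, and let $c_t=(1-t)c+tc'$. The action of the first $n$ steps of the common orbit is $c\cdot(x_n-x_0)-n\alpha(c)+O(1)$, and likewise with $c'$. It is also at least $c_t\cdot(x_n-x_0)-n\alpha(c_t)-O(1)$. Hence $\alpha$ is affine on $[c,c']$.

For small $t>0$, the classes $c_t$ and $c_{t/2}$ are in $O$. The $c_{t/2}$-cost of a loop is the average of its $c$-cost and its $c_t$-cost, which are both non-negative. Lemma 1.2 gives $P_c=P_{c_t}$ everywhere, so $c=c'$.

Thus $(x,c)\mapsto(x,P_c(x))$ is injective, and it is open by invariance of domain. If $O=\R^d$, its image is also closed, by the last assertion of lemma 1.1. \fin

The next lemma is classical (see [McK-Me-St]).

\stat{Lemma 2.2}{Let $P$ be a closed Lipschitz 1-form with invariant graph. Then $P=dW$ for a solution $W$ which calibrates every point of the graph.}

\pf Let $W$ be the primitive of $P$ vanishing at $0$. For each $y$, the coercive function $x\mapsto W(x)+S(x,y)$ has exactly one critical point, given by $F(x,P(x))=(y,P(y))$. Its minimum is therefore a differentiable function of $y$ with differential $P(y)$. So it differs from $W(y)$ by a constant. \fin

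When $O$ is integrable and $c\in O$, we write $W_c$ for the solution given by the leaf, and $D_c=D_{W_c}$.

\stat{Proposition 2.3}{Let $O$ be integrable and $Q\subset O$ compact. There are $\e_0>0$ and $C$ such that the following hold for all $c\in Q$.

(a) Every point at which $D_c<\e_0$ lies on a leaf.

(b) If some loop of type $(N,r)$ has $c$-cost less than $\e_0$, then at every $x$ there is a loop of this type whose $c$-cost is no greater.

(c) For every integer $m\geq C$ there is a type $(N,r)$, with $N\leq m^d$ and $|r|\leq CN$, such that at every $x$ some loop of this type has $c$-cost at most $C/m^2$.

\noindent In particular every point is an Aubry point of $c$, and $W_c$ is the only solution of class $c$.}

\pf The union of the leaves is open, so (a) follows from lemma 1.1(c).

Let $f(x)$ be the least $c$-cost of a loop of type $(N,r)$ at $x$. This is a continuous function. If $f(x)<\e_0$, then by (a) a loop realizing $f(x)$ is a segment of an orbit on some leaf $c'$. Its action is $c'\cdot r-N\alpha(c')$, which is a lower bound for the actions of all loops of this type. So $f(x)=\min f$. The set $\{f<\e_0\}$ is therefore open and closed, which proves (b).

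Take an orbit on the leaf $c$. By the pigeonhole principle, $x_j=x_i+r+h$ for some $0\leq i<j\leq m^d$, $r\in\Z^d$ and $|h|\leq\sqrt d/m$. The loop $x_i,\dots,x_{j-1},x_i+r$ has $c$-cost $D_c(x_{j-1},x_j-h)=O(|h|^2)$. Now (c) follows from (b) and lemma 1.1(a). \fin

\sect{3. Construction of periodic orbits}

In [Arc], periodic orbits through every point are obtained by Busemann's method, which uses the uniqueness of extremal segments with given endpoints. That uniqueness is not available here, and we use Morse theory instead.

\stat{Proposition 3.1}{Let $v\in\Q^d$, $b>\beta(v)$ and $\kappa>0$. Assume that no periodic orbit with rotation vector $v$ and mean action at most $b$ has its mean index in $(0,\kappa)$. Then for every $x$, and every $N\geq1$ with $Nv\in\Z^d$, there is a loop of type $(N,Nv)$ at $x$ with mean action $\beta(v)$.}

We shall show that homology classes of degree $d$ survive when the period is doubled, and that a certain torus of loops does not survive many doublings. Homology has coefficients in $\Z/2$. Given a function on a space $X$, we write $X^a$ for the set where it is less than $a$.

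\stat{Lemma 3.2}{Let $X$ be a manifold with a smooth involution, and $Y$ its fixed set. Let $f$ be an invariant $C^2$ function which is proper and bounded below. Assume that each critical point with value at most $b$ is of one of two kinds:

(1) the Hessian is positive definite on a subspace of codimension $d$;

(2) the index is at least $d+2$ and, if the point lies in $Y$, so is the index of $f_{|Y}$.

\noindent Then $H_d(Y^b,Y^a)\to H_d(X^b,X^a)$ is injective for every $a<b$.}

\pf Take a relative cycle of $(Y^b,Y^a)$ which bounds in $(X^b,X^a)$. The chains involved are compact, so for some $\eta>0$ the same holds with the levels $a-3\eta$ and $b-3\eta$.

For a finite group action, invariant Morse functions are dense among invariant functions [Wa]. Choose a smooth invariant function $g$ with $|g-f|<\eta$ which is Morse and $C^2$-close to $f$ on the compact set $\{f\leq b\}$. If the approximation is good enough, its critical points in this set are still of the two kinds. Choose regular values $a'\in(a-2\eta,a-\eta)$ and $b'\in(b-2\eta,b-\eta)$ with $a'<b'$. It suffices to prove the lemma for $g$, $a'$ and $b'$.

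By invariance, the critical points of $g_{|Y}$ are those of $g$ which lie in $Y$, and they are non-degenerate. Suppose first that there is at most one critical value between the two levels. The source then has a basis made of the descending discs of the critical points of index $d$ of $g_{|Y}$. These points are of the first kind, so they also have index $d$ in $X$. The same discs are part of a basis of the target, and injectivity follows.

In general we use induction on the number of critical values. Let $m$ be a regular value separating them, and let $\zeta$ be in the kernel. Its image in $H_d(Y^{b'},Y^m)$ is zero by induction, so $\zeta$ comes from some $\zeta'\in H_d(Y^m,Y^{a'})$. No critical point has index $d+1$, so $H_{d+1}(X^{b'},X^m)=0$. Hence $H_d(X^m,X^{a'})\to H_d(X^{b'},X^{a'})$ is injective, and $\zeta'$ vanishes in $H_d(X^m,X^{a'})$. By induction $\zeta'=0$. \fin

\noindent{\it Proof of proposition 3.1} : For $Mv\in\Z^d$, let $\Lambda_M\simeq\T^d\times\R^{d(M-1)}$ be the space of loops of type $(M,Mv)$ modulo $\Z^d$. The mean action $L$ is proper on $\Lambda_M$, and its critical points are periodic orbits. The space $\Lambda_M$ is the fixed set of the involution $(x_n)\mapsto(x_{n+M}-Mv)$ of $\Lambda_{2M}$.

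Assume that $M\kappa\geq2d+2$. Disconjugate critical points are of the first kind in lemma 3.2. By (1), the other critical points with $L\leq b$ are of the second kind. Consequently
$$H_d(\Lambda_M^b,\Lambda_M^a)\longrightarrow H_d(\Lambda^b_{2^kM},\Lambda^a_{2^kM})\quad\hbox{is injective for all }k\hbox{ and all }a<b.\eqno(3)$$

We now move loops one point at a time. This is the device of Bangert and Klingenberg [Ba-Kl]. For $t\in[0,1]$ and $0\leq n<M$, let
$$\chi^M_n(t)=\min\big(1,\max(0,Mt-n)\big).$$
Extend this function by $\chi_n^M(t+1)=\chi_n^M(t)+1$, and apply it coordinatewise to $t\in\R^d$. For a loop $y$ with rotation vector $v$ and any period, define $\Gamma_{y,M}:\T^d\to\Lambda_M$ by
$$\Gamma_{y,M}(t)_n=y_n+\chi_n^M(t),\qquad 0\leq n<M.$$
All but at most $2d+1$ steps of this loop are integer translates of steps of $y$, and the remaining steps are bounded. So if $y$ has mean action $m(y)$, each segment of length $l$ within $[0,M]$ has action at most $l\,m(y)+C_y$, where $C_y$ does not depend on $M$ or $t$.

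Choose $y$ with $m(y)<b$. For all large $M$, the map $\Gamma=\Gamma_{y,M}$ satisfies $b_1=\max L\circ\Gamma<b$. Fix such an $M$. Let $a\in(\beta(v),b)$, and choose $y'$ with $m(y')<a$. Put $M'=2^kM$ and $\Gamma'=\Gamma_{y',M'}$. For $\lambda\in[0,1]$, the formula
$$\big(1-\chi_n^{M'}(\lambda)\big)\,\Gamma(t)_n+\chi_n^{M'}(\lambda)\,\Gamma'(t)_n,\qquad0\leq n<M',$$
defines a homotopy from $\Gamma$ to $\Gamma'$ in $\Lambda_{M'}$. Each of its loops consists of a segment of $\Gamma'(t)$, a segment of $\Gamma(t)$ and at most three other steps. These steps are bounded independently of $k$, because all terms stay at bounded distance from $nv+t$. Along the homotopy we thus have $L\leq\max(b_1,m(y'))+O(1/M')$.

For large $k$, the homotopy lies in $\Lambda^b_{M'}$ and ends in $\Lambda^a_{M'}$. By (3), the class $\Gamma_*[\T^d]$ vanishes in $H_d(\Lambda_M^b,\Lambda_M^a)$, so it comes from $H_d(\Lambda_M^a)$. Since $t\mapsto\Gamma(t)_0$ has degree one, the map $(x_n)\mapsto x_0$ from $\Lambda_M^a$ to $\T^d$ is non-zero on $H_d$, and hence onto. Letting $a$ decrease to $\beta(v)$ proves the proposition for all large periods $M$.

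Finally, take such loops at $x$ with periods $M$ and $M+N$. Both of them, and their concatenation, have mean action $\beta(v)$. So all three are periodic extremal sequences. The concatenation shares a step with each of the two loops, so these are the same orbit. It has periods $M$ and $M+N$, and therefore period $N$. \fin

\noindent{\it Proof of theorem 1} : A periodic orbit of mean $c$-cost less than $\e_0$ has a point at which $D_c<\e_0$. So (a) implies (b), by proposition 2.3(a) and lemma 2.2. Clearly (b) implies (c).

Assume (c), and let
$$V=\{v\in\R^d:\ \beta(v)+\alpha(c)-c\cdot v<\e/2\}.$$
This is an open neighbourhood of the subdifferential $\partial\alpha(c)$. Proposition 3.1 applies to each rational $v\in V$, with $b=\beta(v)+\e/2$ and $\kappa=\e$. Hence
$$\hbox{if }r/N\in V,\hbox{ then at every }x\hbox{ some loop of type }(N,r)\hbox{ has action }N\beta(r/N).\eqno(4)$$
For $c'$ near $c$, pick $v\in\partial\alpha(c')\subset V$. Dirichlet's theorem gives types $(N,r)$ with $N\to\infty$ and $r-Nv\to0$. The loops in (4) have $c'$-cost
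$$N\big(\beta(r/N)-\beta(v)\big)-c'\cdot(r-Nv).$$
This tends to $0$, because $\beta$ is locally Lipschitz. So every point is an Aubry point of $c'$, and proposition 2.1 gives (a). If only finitely many periodic orbits have positive mean index, this applies to every class, and proposition 2.1 gives the last assertion. \fin

\noindent{\it Proof of the corollary} : Let $g$ be the metric and ${\rm dist}$ the lifted distance on $\R^d$. Put
$$S(x,y)=\tfrac12(1-\chi)\,{\rm dist}(x,y)^2+\tfrac12\chi\,|y-x|^2.$$
Here $\chi\in[0,1]$ is a fixed smooth function of $\log|y-x|/\log\delta$, equal to $0$ for $|y-x|\leq\delta^2$ and to $1$ for $|y-x|\geq\delta$. We have $-\partial_1\partial_2S=(1-\chi)g_x+\chi\,{\rm Id}+O(1/|\log\delta|)$, so $S$ is a generating function when $\delta$ is small.

The function $S$ is comparable to $|y-x|^2$, so $\partial\alpha(0)=\{0\}$. An orbit of small mean action has a short step, and is therefore a geodesic sampled at integer times. Its index is the usual Morse index of that geodesic.

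Suppose that only finitely many non-contractible closed geodesics have conjugate points. On each of them, a rotation vector $v\neq0$ determines the speed, and hence the mean index. So proposition 3.1 applies to all small rational $v\neq0$. Its conclusion also holds for $v=0$, thanks to the constant loops. Thus (4) holds on a neighbourhood of $0$, and as above the class $0$ has an integrable neighbourhood. Its leaf is the zero section. Hence all slow geodesics are disconjugate, and $g$ has no conjugate points. A Riemannian torus without conjugate points is flat [Bu-Iv]. \fin

\sect{4. H\"older continuity of the foliation}

From now on $O$ is integrable, and constants are uniform on compact subsets of $O$. If a loop at $x$ has $c$-cost $a\leq1$ and $c'$-cost $a'\leq1$, then lemma 1.1(c), applied to its first step, gives
$$|P_c(x)-P_{c'}(x)|^2\leq2K(a+a').\eqno(5)$$

\noindent{\it Proof of theorem 2 (i)} : Let $\delta=|c-c'|$ be small. The loops of proposition 2.3(c) have $c$-cost $O(m^{-2})$. Since $\alpha$ is locally Lipschitz, their $c'$-cost is $O(m^{-2}+m^d\delta)$. Apply (5) with $m=\lceil\delta^{-1/(d+2)}\rceil$. \fin

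Write $\langle\xi\rangle$ for the distance from $\xi$ to $\Z^d$. We call $v$ {\it Diophantine} if $\inf_{n\geq1}n^{1/d+\eta}\langle nv\rangle>0$ for every $\eta>0$. Almost every vector is Diophantine.

\stat{Lemma 4.1}{Almost every point of the foliated set lies on a leaf $c_0$ with the following properties. The set $\partial\alpha(c_0)$ is a single Diophantine vector $v_0$, and near $(c_0,v_0)$
$$\beta(v)+\alpha(c)-c\cdot v=O\big(|c-c_0|^2+|v-v_0|^2\big).\eqno(6)$$}

\pf Let $Z$ be the union of the leaves over a compact set $Q\subset O$. By Birkhoff's theorem, almost every $z\in Z$ has a rotation vector $v$. If $z$ is on the leaf $c$, its mean action is $c\cdot v-\alpha(c)$. This is at least $c''\cdot v-\alpha(c'')$ for every $c''$, so $v\in\partial\alpha(c)$. Let $\nu$ be the image of the Lebesgue measure on $Z$ under $z\mapsto c+v$.

We use Moreau's decomposition (see [Ro, section 31]). Each $u\in\R^d$ is uniquely $c(u)+v(u)$ with $v(u)\in\partial\alpha(c(u))$, and both maps are $1$-Lipschitz gradients of convex functions.

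Let $u_0=c_0+v_0$ be such a decomposition, with $c_0\in Q$. The Birkhoff average of $D_{c_0}$ at $z$ is
$$(c-c_0)\cdot v-\alpha(c)+\alpha(c_0)\leq(c-c_0)\cdot(v-v_0).$$
The set of $z$ for which the right-hand side is at most $t$ is invariant. So $D_{c_0}\leq2t$ on at least half of its measure. Lemma 1.1(c) then gives, for $t\leq1/2$,
$$\nu\{u:\ (c(u)-c_0)\cdot(v(u)-v_0)\leq t\}\leq Ct^{d/2}.\eqno(7)$$
In particular, the ball of centre $u_0$ and radius $\e$ has measure at most $C\e^d$. So $\nu$ has a bounded density $h$.

For $\nu$-almost every $u_0$, this is a Lebesgue point of $h$ with $h(u_0)>0$, and the derivatives $Dc$ and $Dv={\rm Id}-Dc$ exist at $u_0$ and are symmetric. Suppose that one of them has a unit vector $e$ in its kernel. The quadratic form $\xi\mapsto Dc\,\xi\cdot Dv\,\xi$ has $e$ in its kernel and is at most $|\xi|^2/4$. For any $M$ and all small $\e$, the set in (7) with $t=\e^2$ therefore contains the cylinder
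$$\{u_0+\e(se+\xi):\ |s|\leq M,\ \xi\perp e,\ |\xi|\leq1\}.$$
Letting $\e\to0$ bounds $Mh(u_0)$ independently of $M$, which is absurd. So both derivatives are invertible.

It follows that $|c(u)-c_0|$ and $|v(u)-v_0|$ are comparable to $|u-u_0|$ near $u_0$. The convex sets $\partial\alpha(c_0)$ and $\partial\beta(v_0)$ are thus single points. Hence every $c$ near $c_0$ is $c(u)$ for some $u$ near $u_0$, and likewise for $v$. The two non-negative quantities
$$\alpha(c(u))-\alpha(c_0)-v_0\cdot(c(u)-c_0),\qquad\beta(v(u))-\beta(v_0)-c_0\cdot(v(u)-v_0)$$
have sum $(c(u)-c_0)\cdot(v(u)-v_0)$. They are therefore $O(|c(u)-c_0|^2)$ and $O(|v(u)-v_0|^2)$ respectively, which gives (6).

Finally, by the area formula, the preimage of a null set under $u\mapsto v(u)$ is $\nu$-null. So $v_0$ is almost surely Diophantine. \fin

\noindent{\it Proof of theorem 2 (ii)} : Let $c_0$ and $v_0$ be as in the lemma. Put $\delta=|c'-c_0|$ and $R=\delta^{-d/(d+1)}$, and let $\delta\to0$. Dirichlet's theorem gives $N\leq R$ and $r$ with $|Nv_0-r|\leq CR^{-1/d}$. Since $v_0$ is Diophantine, $N\geq R^{1-o(1)}$. Hence $|r/N-v_0|\leq\delta^{1-o(1)}$.

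By theorem 1, statement (4) holds near $v_0$. By (6), the loops it provides have $c_0$-cost and $c'$-cost at most $R\,\delta^{2-o(1)}=\delta^{2\gamma_d-o(1)}$. We conclude by (5). \fin

\sect{5. The case of the annulus}

Let $d=1$. The dynamics on the leaf $c$ is given by an increasing homeomorphism $f_c$ of $\R$. Both $P_c(x)$ and $f_c(x)$ increase with $c$. The rotation number $\rho(c)$ is continuous and belongs to $\partial\alpha(c)$, so $\alpha'=\rho$.

\stat{Proposition 5.1}{The function $\rho$ is locally $\gamma$-H\"older on $O$ for every $\gamma<1$.}

\pf For a compact interval $I\subset O$, let
$$E(I)=\int_I\int_I|\rho(c)-\rho(c')|\,dc\,dc'.$$
We compute $E(I)$ by counting crossings, as in Crofton's formula. Represent a step $(x,y)$ by the segment from $(0,x)$ to $(1,y)$ in $[0,1]\times\T$. The invariant area is $b\,dx\,dy$, where $b=-\partial_1\partial_2S>0$. Its image under the map which sends a point to the class of its leaf is $dc$.

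Two distinct lifted minimizing orbits cross at most once (Aubry's lemma, see [Ba]). So distinct orbits on the leaves $c$ and $c'$ cross $n|\rho(c)-\rho(c')|+O(1)$ times in $n$ steps. By invariance, $E(I)$ is the integral of the number of crossings over all pairs of steps with classes in $I$.

A pair of steps with a marked crossing is described by the crossing point $(t,\xi)$ and the two slopes $w,w'$. This change of variables has Jacobian $|w-w'|$. For each $c$, there is exactly one slope $w_c=w_c(t,\xi)$ such that $\xi+(1-t)w_c=f_c(\xi-tw_c)$. It is continuous in $(t,\xi,c)$ and increasing in $c$. With $B(w)=b(\xi-tw,\xi+(1-t)w)$, we obtain
$$E([c_1,c_2])=\int_{[0,1]\times\T}\int_{w_{c_1}}^{w_{c_2}}\int_{w_{c_1}}^{w_{c_2}}|w-w'|\,B(w)B(w')\,dw\,dw'\,dt\,d\xi.$$

If $c_1$ and $c_2$ are within $s$ of $c$, the inner double integral equals $\frac13B(w_c)^2(w_{c_2}-w_{c_1})^3$, up to a factor which tends uniformly to $1$ as $s\to0$. Now $(m+m')^3\leq4(m^3+m'^3)$ for $m,m'\geq0$. So for every $\e>0$ there is $s_0>0$, locally uniform in $c$, such that
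$$E([c-s,c+s])\leq4(1+\e)\big(E([c-s,c])+E([c,c+s])\big)\quad\hbox{for }s\leq s_0.\eqno(8)$$

On the other hand, $E([c_1,c_2])=2\int_{c_1}^{c_2}(y-c_1)(c_2-y)\,d\rho(y)$. Consider the $C^1$ function
$$M(s)=\int_{|y-c|<s}(s-|y-c|)^2\,d\rho(y).$$
The left-hand side of (8) is $2(sM'-M)$, and the sum on the right is $sM'-2M$. Hence (8) reads
$$(3+4\e)M\leq(1+2\e)\,sM'.$$
This gives $M(s)\leq Cs^{(3+4\e)/(1+2\e)}$ for $s\leq s_0$. Since $M(2s)\geq s^2\big(\rho(c+s)-\rho(c-s)\big)$, the proposition follows. \fin

\stat{Lemma 5.2}{If $c<c'$ are close enough, then for all integers $N\geq1$ and $r$,
$$\|P_{c'}-P_c\|^2\leq C\int_c^{c'}|N\rho(y)-r|\,dy.$$}

\pf Suppose first that $r/N\leq\rho(c)$. Then $f_c^N(x)\geq x+r$ for all $x$. This is standard if $r/N<\rho(c)$. If $r/N=\rho(c)$, the leaf contains a loop of type $(N,r)$ and cost $0$. Proposition 2.3(b) and lemma 1.1(c) then give $f_c^N(x)=x+r$ for all $x$.

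The function $U=W_{c'}-W_c$ is increasing. Along the orbit $x_n=f_c^n(x)$ we get
\begin{align*}
\sum_{n=0}^{N-1}D_{c'}(x_n,x_{n+1})&=N\big(\alpha(c')-\alpha(c)\big)+U(x_0)-U(x_N)\\
&\leq N\big(\alpha(c')-\alpha(c)\big)-r(c'-c)=\int_c^{c'}(N\rho(y)-r)\,dy.
\end{align*}
Lemma 1.1(c), applied to the first step, gives the estimate.

If $r/N\geq\rho(c')$, we argue in the same way with an orbit of $f_{c'}$. In the remaining case, we split $[c,c']$ at a class of rotation number $r/N$. \fin

\noindent{\it Proof of theorem 2 (iii)} : Let $\delta=c'-c>0$ be small, and let $\gamma<1$. Choose $N\leq\delta^{-\gamma/2}$ and $r$ with $|N\rho(c)-r|\leq\delta^{\gamma/2}$. By proposition 5.1, $|N\rho-r|\leq C\delta^{\gamma/2}$ on $[c,c']$. Lemma 5.2 gives $\|P_{c'}-P_c\|\leq C\delta^{1/2+\gamma/4}$. \fin

\sect{6. Construction of examples}

We prove theorem 3 by successive conjugations of $G(x,p)=(x+p,p)$, in the manner of Anosov and Katok [An-Ka]. Each conjugacy rescales by a fixed factor near a piece of one orbit, while hardly changing the twist. We first build a model for it.

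Let $(u,s)$ be coordinates on $\R^d\times\R^d$, and let $U_\tau(u,s)=(u+\tau s,s)$. Matrices are written in blocks of size $d$.

\stat{Lemma 6.1}{Let $\lambda>2^{-1/2}$. There is $\tau_0\in(\frac12,1)$ such that, for every $\e>0$, there is a smooth path $(h_\tau)_{\tau\in\R}$ of Hamiltonian diffeomorphisms supported in the unit ball and preserving $\{s=0\}$, with the following properties.

(a) $h_\tau={\rm id}$ for $|\tau|\geq1$, and $h_\tau=h_0$ for $|\tau|\leq\tau_0$.

(b) $h_0(u,s)=(\lambda u,s/\lambda)$ near the origin.

(c) If $X_\tau=(\partial_\tau h_\tau)\circ h_\tau^{-1}$, the upper right block of $U_\tau\,DX_\tau\,U_\tau^{-1}$ has norm at most $\e$ everywhere.}

\pf Choose $\tau_0\in(\frac12,1)$ with $\tau_0<\lambda^2$. There is a smooth positive even function $g$, equal to $\lambda^{-2}$ on $[0,\tau_0]$ and to $1$ on $[1,\infty)$, with $\int_0^1g=1$. For $\sigma\in[0,1]$, put $g_\sigma=1+\sigma(g-1)$, $J=g_\sigma^{-1/2}$, $H(\tau)=\int_0^\tau g_\sigma$, and
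$$A_{\tau,\sigma}=U_\tau^{-1}\begin{pmatrix}J&JH\\0&1/J\end{pmatrix}.$$
We have $A_{\tau,0}={\rm Id}$. For each $\sigma$, the path $\tau\mapsto A_{\tau,\sigma}$ satisfies (a), and for $\sigma=1$ it satisfies (b). Since $J^2H'=1$,
$$U_\tau\,(\partial_\tau A_{\tau,\sigma})A_{\tau,\sigma}^{-1}\,U_\tau^{-1}=\begin{pmatrix}J'/J&0\\0&-J'/J\end{pmatrix}.\eqno(9)$$

It remains to cut off these linear maps, and we do so in $m$ small steps. The matrix $A_{\tau,i/m}A^{-1}_{\tau,(i-1)/m}$ is the time-one map of a Hamiltonian $Q_{i,\tau}=a_i(\tau)\,u\cdot s+b_i(\tau)|s|^2$. The coefficients and their derivatives are $O(1/m)$.

Fix a smooth function $\phi$, supported in the unit ball and equal to $1$ near $0$. Let $k_{i,\tau}$ be the time-one map of $\phi(z/r_i)Q_{i,\tau}(z)$. It preserves $\{s=0\}$, where this Hamiltonian vanishes. Choose $1=r_1>r_2>\dots>r_m$ decreasing so fast that $(k_{i-1,\tau}\circ\dots\circ k_{1,\tau})^{-1}$ equals $A^{-1}_{\tau,(i-1)/m}$ on the ball of radius $r_i$. Then $h_\tau=k_{m,\tau}\circ\dots\circ k_{1,\tau}$ satisfies (a) and (b).

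Put $r_{m+1}=0$. On the region $r_{i+1}\leq|z|\leq r_i$, the field $X_\tau$ is the one which generates the path $k_{i,\tau}\circ A_{\tau,(i-1)/m}$. After rescaling by $r_i$, the map $(\tau,z)\mapsto k_{i,\tau}(z)-z$ is $O(1/m)$ in $C^2$. The rescaling does not change $DX_\tau$. So on this region $DX_\tau$ differs by $O(1/m)$ from $(\partial_\tau A_{\tau,(i-1)/m})A^{-1}_{\tau,(i-1)/m}$. By (9), property (c) holds for large $m$. \fin

\noindent{\it The boxes.} Fix a badly approximable vector $\omega$, so that $\langle k\omega\rangle\geq\kappa|k|^{-1/d}$ for some $\kappa>0$ and all integers $k\neq0$. Fix $\eta>0$ and $\lambda>2^{-1/2}$. For $n\geq n_0$, where $n_0$ is large, let
$$N_n=2^n,\qquad\ell_n=N_n^{-1/d-\eta},\qquad R_{n,t}(u,s)=G^t\Big(\ell_nu,\ \omega+\frac{\ell_n}{N_n}s\Big).$$
For integers $|t|\leq N_n+1$, the image $B_{n,t}$ of the closed unit ball under $R_{n,t}$ projects within distance $3\ell_n$ of $t\omega$. For fixed $n$, these sets are pairwise disjoint. Those with $|t|\leq N_n$ are the {\it boxes of stage $n$}.

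Call a time $t$ with $N_{n-1}+2\leq|t|\leq N_n$ {\it free} if $B_{n,t}$ and $B_{n,t+1}$ meet no box of an earlier stage.

\stat{Lemma 6.2}{If $n_0$ is large, there are integers $L_n=O(N_n^{1/(1+d\eta)})$ such that, among any $L\geq L_n$ consecutive times in this range, at least half are free.}

\pf If $t$ is not free, then $\langle(t-t')\omega\rangle\leq6\ell_j$ for some $j<n$ and some $|t'|\leq N_j+1$. The integers $k$ with $\langle k\omega\rangle\leq6\ell_j$ are separated by at least $\kappa'N_j^{1+d\eta}$, for a constant $\kappa'>0$. Since $0<|t-t'|\leq2N_n$, only the stages with $\kappa'N_j^{1+d\eta}\leq2N_n$ can occur. Summing over these stages, the number of times which are not free is at most
$$\sum_j(2N_j+3)\Big(\frac{L}{\kappa'N_j^{1+d\eta}}+1\Big)\leq CN_{n_0}^{-d\eta}L+CN_n^{1/(1+d\eta)}.$$
This proves the lemma. \fin

\noindent{\it The conjugacies.} Divide $[N_{n-1}+2,N_n]$ and its mirror image into blocks with integer endpoints and lengths between $L_n$ and $2L_n$. Put $\sigma(t)=t/N_n$ at the endpoints of the blocks and for $|t|\leq N_{n-1}+2$. Inside each block, let $\sigma(t+1)-\sigma(t)$ take one common value at the free times, and vanish at the other times. Then
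$$0\leq\sigma(t+1)-\sigma(t)\leq2/N_n,\qquad|\sigma(t)-t/N_n|\leq2L_n/N_n\longrightarrow0.$$

Given a path $h$ as in lemma 6.1, define $\Psi_n=R_{n,t}\circ h_{\sigma(t)}\circ R_{n,t}^{-1}$ on the boxes of stage $n$, and $\Psi_n={\rm id}$ elsewhere. The map $G_n=\Psi_nG\Psi_n^{-1}$ differs from $G$ only on boxes $B_{n,t}$ with $t$ free. On such a box,
$$G_n=G\circ R_{n,t}\circ h_{\sigma(t+1)}\circ h_{\sigma(t)}^{-1}\circ R_{n,t}^{-1}.$$
The derivative of $h_{\sigma(t+1)}\circ h^{-1}_{\sigma(t)}$ is
$${\rm Id}+\big(\sigma(t+1)-\sigma(t)\big)DX_{\sigma(t)}+O(N_n^{-2}).$$
Conjugating by $DR_{n,t}$ amounts to conjugating by $U_{t/N_n}$, then multiplying the upper right block by $N_n$ and dividing the lower left block by $N_n$. So for a fixed path $h$, property (c) gives $\|DG_n-DG\|\leq2\e+o(1)$ as $n\to\infty$.

At stage $n$ we use the path associated with a number $\e_n$. We let $\e_n$ decrease to $0$ so slowly that, for all $n\geq n_0$, we have $\|DG_n-DG\|\leq3\e_n$ and (b) holds on the ball of radius $N_n^{-\eta}$. By increasing $n_0$, we may take $\e_{n_0}$ as small as we wish. Put
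$$\Phi_n=\Psi_{n_0}\circ\dots\circ\Psi_n,\qquad F_n=\Phi_n\,G\,\Phi_n^{-1}.$$

\stat{Proposition 6.3}{The maps $F_n$ converge in the $C^1$ topology to a twist map $F$ without conjugate points. The torus $\{p=\omega\}$ is a leaf of $F$. The tori $\Phi_n(\T^d\times\{c\})$ are graphs of equi-Lipschitz closed forms of class $c$.}

\pf If $t$ is free at stage $n$, then $\Phi_{n-1}$ is the identity on $B_{n,t}$ and $B_{n,t+1}$. So $F_{n-1}=G$ and $F_n=G_n$ on $B_{n,t}$. Outside these boxes, $F_n=F_{n-1}$. The modifications made at different stages have disjoint supports, and their $C^1$ sizes tend to $0$. Hence $F_n$ converges in $C^1$ to a symplectic map $F$, which is close to $G$ and equal to $G$ outside a compact set.

Write $F(x,p)=(y,p')$. Since $\partial y/\partial p$ is close to the identity, $(x,y)$ are global coordinates on the universal cover. The closed form $p'\,dy-p\,dx$ has a $C^2$ primitive $S$, which satisfies the twist inequality. For $r\in\Z^d$, the difference $S(x+r,y+r)-S(x,y)$ is constant, and it vanishes for large $|y-x|$ because $F=G$ there. So $S$ is a generating function. In the same way, the $F_n$ have generating functions $S_n\to S$ with uniformly bounded second derivatives.

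Fix $n$, and consider the set of $c$ for which the invariant Lagrangian torus $\Phi_n(\T^d\times\{c\})$ is transverse to the fibres. It is open and contains all large $c$. For $c$ in this set, the projection is a covering of degree one, so the torus is a graph. Its class is $c$, because $\Phi_n$ is Hamiltonian. By lemma 2.2 and (2), its slope is bounded in terms of $\|D^2S_n\|$. So the set is also closed, and it is all of $\R^d$.

By lemma 2.2, all orbits of $F_n$ are minimizing. The same holds for $F$ in the limit, so $F$ is without conjugate points and theorem 1 applies. By lemma 2.2 and proposition 2.3, every invariant Lipschitz Lagrangian graph of $F$ is a leaf. This applies to $\{p=\omega\}$, which is preserved by $G$ and by every $\Psi_n$. \fin

By construction,
$$\Psi_n(x,\omega+q)=(\lambda x,\ \omega+q/\lambda)\quad\hbox{when }|(x,N_nq)|\leq N_n^{-1/d-2\eta}.\eqno(10)$$

\noindent{\it Proof of theorem 3 (i)} : Take $\eta<1/2$ and $\lambda=2^{-1/2+\eta}$. Let $q_n$ be a vector of norm $N_n^{-1-1/d-2\eta}$. Since $1/\lambda<2$, formula (10) applies successively at the stages $n,n-1,\dots,n_0$. It gives
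$$z_n:=\Phi_n(0,\omega+q_n)=(0,\ \omega+\lambda^{-(n-n_0+1)}q_n).$$
For $m>n$, the map $\Psi_m$ preserves the set $\{|p-\omega|\leq N_n^{-1-1/d}\}$. So $z_n$ lies on a leaf of $F_m$ whose class is within $N_n^{-1-1/d}$ of $\omega$. As $m\to\infty$, a subsequence of these graphs converges to an invariant graph of $F$ through $z_n$. This is a leaf, and its class $c_n$ satisfies
$$|c_n-\omega|\leq N_n^{-1-1/d},\qquad|P_{c_n}(0)-P_\omega(0)|\geq C^{-1}N_n^{-1/2-1/d-3\eta}.$$
Any H\"older exponent at $\omega$ is therefore at most
$$\frac{1/2+1/d+3\eta}{1+1/d}=\gamma_d+\frac{3d\eta}{d+1}.$$
For small $\eta$ this is less than the prescribed $\gamma$. \fin

\noindent{\it Proof of theorem 3 (ii)} : Take $\lambda=2^{1/d+2\eta}$, and let $\Delta_n=\{(x,\omega):|x|<\lambda^{-n}\}$. By (10), $\Psi_n(\Delta_n)=\Delta_{n-1}$. So $\Delta=\Phi_n(\Delta_n)$ is an open ball of the leaf $\{p=\omega\}$ which does not depend on $n$.

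Fix $k\geq1$. For large $n$, the sets $G^k(\Delta_n)$ and $\Delta_n$ are disjoint, and hence so are $F_n^k(\Delta)$ and $\Delta$. Since $\Delta$ is open in the leaf, $F^k(\Delta)\cap\Delta=\emptyset$ in the limit. Thus $\Delta$ is wandering. When $d=1$, the rotation number of $F$ on this leaf is the irrational number $\omega$, by continuity. \fin

\bigskip\bigskip
\begingroup\parindent=0pt\parskip=8pt

[AABZ] ARCOSTANZO M., ARNAUD M.-C., BOLLE P., ZAVIDOVIQUE M., {\it Tonelli Hamiltonians without conjugate points and $C^0$ integrability}, Math. Z., 280 (2015), 165--194.

[An-Ka] ANOSOV D.V., KATOK A.B., {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc., 23 (1970), 1--35.

[Arc] ARCOSTANZO M., {\it The $C^0$ integrability of symplectic twist maps without conjugate points}, arXiv:1606.03132.

[Ar-Za] ARNAUD M.-C., ZAVIDOVIQUE M., {\it Actions of symplectic homeomorphisms/diffeomorphisms on foliations by curves in dimension 2}, Ergodic Theory Dynam. Systems, 43 (2023); arXiv:2011.01546.

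[Ba] BANGERT V., {\it Mather sets for twist maps and geodesics on tori}, Dynamics Reported, 1 (1988), 1--56.

[Ba-Kl] BANGERT V., KLINGENBERG W., {\it Homology generated by iterated closed geodesics}, Topology, 22 (1983), 379--388.

[Bi-McK] BIALY M.L., MacKAY R.S., {\it Symplectic twist maps without conjugate points}, Israel J. Math., 141 (2004), 235--247.

[Bu-Iv] BURAGO D., IVANOV S., {\it Riemannian tori without conjugate points are flat}, Geom. Funct. Anal., 4 (1994), 259--269.

[Ch-Su] CHENG J., SUN Y., {\it A necessary and sufficient condition for a twist map being integrable}, Science in China (Series A), 39 (1996), 709--717.

[Fl-LC] FLORIO A., LE CALVEZ P., {\it Torsion of instability zones for conservative twist maps on the annulus}, Nonlinearity, 34 (2021); arXiv:2006.04447.

[Ga-Th] GARIBALDI E., THIEULLEN P., {\it Minimizing orbits in the discrete Aubry--Mather model}, Nonlinearity, 24 (2011), 563--611.

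[Go] GOL\'E C., {\it Symplectic twist maps}, World Scientific, 2001.

[McK-Me-St] MacKAY R.S., MEISS J.D., STARK J., {\it Converse KAM theory for symplectic twist maps}, Nonlinearity, 2 (1989), 555--570.

[Ro] ROCKAFELLAR R.T., {\it Convex analysis}, Princeton University Press, 1970.

[Wa] WASSERMAN A.G., {\it Equivariant differential topology}, Topology, 8 (1969), 127--150.

\endgroup
\end{document}
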